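# Free entropy for all limits of invariant log-concave matrix ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\chi=\underline\chi=\chi^*$ for every non-commutative law that is a limit, even along a subsequence, of unitarily invariant log-concave matrix ensembles. Earlier theorems required potentials with uniformly Lipschitz gradients that are approximable by trace polynomials. We assume no regularity, no uniform convexity and no approximability. As an application, every integrable convex polynomial multi-matrix model converges to a unique free Gibbs law, for which the three entropies agree. The main tool is a Jackson-type theorem: under such ensembles, equivariant Lipschitz functions are automatically close to non-commutative polynomials of bounded degree.

## 1. Introduction

### 1.1 Notation

Let $E_N=M_N(\mathbb C)_{sa}^m$, let $\tau$ be the normalized trace, and put
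$$\|x\|_2^2=\sum_j\tau(x_j^*x_j),\qquad \|x\|=\max_j\|x_j\|_{op},\qquad B_R=\{x\in E_N:\|x\|\le R\}.$$
Write $\tau(x)=(\tau(x_j))_j\in\mathbb R^m$ and $x^\circ=x-\tau(x)1$. For a random tuple, $\|Z\|_{L^2}^2=\mathbb E\|Z\|_2^2$. *Invariant* and *equivariant* refer to simultaneous unitary conjugation.

Volumes, gradients, entropy $h$ and Fisher information $I$ refer to the Euclidean norm $|x|=N\|x\|_2$. The standard Gaussian $G$ is then a GUE tuple, always taken independent of whatever it is added to. Set
$$h_N=N^{-2}h,\qquad I_N=N^{-2}I,\qquad v_N=N^{-2}\log\operatorname{vol}.$$
This normalization absorbs the usual term $\frac m2\log N$.

Let $\Sigma_R$ be the compact space of tracial laws of self-adjoint $m$-tuples of norm at most $R$, and let $\lambda_x$ be the law of $x$. With $\Gamma_R(O)=\{x\in B_R:\lambda_x\in O\}$, define
$$\chi_R(\lambda)=\inf_{O\ni\lambda}\limsup_N v_N(\Gamma_R(O)),\qquad \chi=\sup_R\chi_R,$$
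where $O$ ranges over neighborhoods of $\lambda$. Define $\underline\chi_R$ and $\underline\chi$ in the same way with $\liminf$. Let $\lambda_t$ be the free convolution of $\lambda$ with a semicircular family of variance $t$. With $\Phi^*$ the free Fisher information,
$$\chi^*(\lambda)=\frac12\int_0^\infty\Big(\frac m{1+t}-\Phi^*(\lambda_t)\Big)dt+\frac m2\log2\pi e.\tag{1.1}$$
These entropies are due to Voiculescu [V1, V2].

### 1.2 Previous results

Biane, Capitaine and Guionnet [BCG] proved $\chi\le\chi^*$. Equality can fail even when both sides are finite [OAI, J3].

To my knowledge, the best general equality theorems for interacting matrices are those of Dabrowski [D] and Jekel [J1]; see the recent account in [J3, §1.1]. Jekel proves $\chi=\underline\chi=\chi^*$ for the limit of ensembles $e^{-N^2V_N}dx$ under a tail condition and these hypotheses:

- (a) $V_N$ is convex;
- (b) $V_N-\frac C2\|\cdot\|_2^2$ is concave, with $C$ independent of $N$;
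- (c) the normalized gradients of $V_N$ are asymptotically approximable by trace polynomials, uniformly on each $B_R$.

To prove that the limit exists he also assumes uniform convexity. A conditional version under the same kind of hypotheses is in [J2].

Hypothesis (b) excludes convex polynomials of degree greater than two. In [J1], these are reached by a cutoff when they are small perturbations of a quadratic. Convergence of polynomial models is also known in perturbative regimes [GM, PS] and under an operator form of strict convexity [GS].

### 1.3 New results

Call $(X^N)_{N\in\mathcal N}$ *admissible* if $\mathcal N\subset\mathbb N$ is infinite and each $X^N$ has an invariant log-concave density on $E_N$. It *converges to* $\lambda$ if $\tau(p(X^N))\to\lambda(p)$ in probability for every non-commutative polynomial $p$. We then call $\lambda$ *log-concave*.

The first theorem removes (b), (c) and the tail condition for invariant ensembles.

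**Theorem A.** *Let an admissible sequence $X^N$ converge to $\lambda$.*

1. *There is $R$ such that $\lambda\in\Sigma_R$ and $\mathbb P(X^N\in B_R)\to1$.*
2. *We have $\chi(\lambda)=\underline\chi(\lambda)=\chi^*(\lambda)$. This number is finite if and only if the covariance matrix of $\lambda$ is nonsingular.*
3. *For every $t>0$, $I_N(X^N+\sqrt tG)\to\Phi^*(\lambda_t)$. Moreover,*
$$h_N(X^N)-\frac1{2N^2}\log\det\operatorname{Cov}\tau(X^N)\longrightarrow\chi(\lambda).\tag{1.2}$$

The correction in (1.2) tends to zero unless the $m$ traces degenerate exponentially at speed $N^2$. Uniform measures on arbitrary invariant convex bodies are allowed. Part 2 controls microstates in all large dimensions, however sparse $\mathcal N$ is.

Neither invariance nor log-concavity can be dropped. Suppose $-\infty<\chi(\lambda)<\chi^*(\lambda)$, as in [OAI]. By upper semicontinuity, $\chi(\lambda_t)<\chi^*(\lambda_t)$ for small $t$. For deterministic microstates $a_N$ of $\lambda$, the ensembles $a_N+\sqrt tG$ are log-concave and converge to $\lambda_t$. Their Haar conjugates are invariant and have the same limit.

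The next theorem assumes no convergence, differentiability or exact invariance.

**Theorem B.** *Let $V\in C(\Sigma_R,\mathbb R)$, and let $V_N:B_R\to\mathbb R$ be convex with $\sup_{B_R}|V_N(x)-V(\lambda_x)|\to0$. Let $\mu_N=Z_N^{-1}1_{B_R}e^{-N^2V_N}dx$, and let $\mathcal G$ be the set of maximizers of $\chi-V$ on $\Sigma_R$.*

1. *We have $N^{-2}\log Z_N\to\max(\chi-V)$. For each neighborhood $O$ of $\mathcal G$ there is $c>0$ such that $\mu_N(\lambda_x\notin O)\le e^{-cN^2}$ for large $N$.*
2. *Every $\lambda\in\mathcal G$ is log-concave, so $\chi(\lambda)=\underline\chi(\lambda)=\chi^*(\lambda)$. Distinct elements of $\mathcal G$ have distinct means.*
3. *Suppose that for each $\delta>0$ there is $\eta>0$ such that, in every dimension,*
$$V(\lambda_{(x+y)/2})\le\tfrac12V(\lambda_x)+\tfrac12V(\lambda_y)-\eta\qquad(x,y\in B_R,\ \|x-y\|_2\ge\delta).\tag{1.3}$$
*Then $\mathcal G$ is a single point.*

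Under (a) and (c), the functions $V_N-V_N(0)$ satisfy the hypothesis of Theorem B on every ball. Thus the laws treated in [J1] are covered.

**Corollary C.** *Let $q$ be a self-adjoint non-commutative polynomial such that $\tau(q(x))$ is convex on every $E_N$ and $\int_{\mathbb R^m}e^{-q}<\infty$. Then $X^N\sim Z_N^{-1}e^{-N^2\tau(q(x))}dx$ converges to the unique bounded law $\lambda$ maximizing $\chi(\lambda)-\lambda(q)$, and*
$$N^{-2}\log Z_N\to\chi(\lambda)-\lambda(q),\qquad h_N(X^N)\to\chi(\lambda)=\underline\chi(\lambda)=\chi^*(\lambda).$$

For example, $q=x_1^4+x_2^4+\beta(x_1+x_2)^6$ is allowed for every $\beta\ge0$.

The following theorem replaces hypothesis (c).

**Theorem D.** *Let $X^N$ be admissible and convergent, let $Y^N=X^N+\sqrt tG$ with $t>0$, and suppose $\mathbb P(Y^N\in B_R)\to1$. Let $F_N:E_N\to M_N(\mathbb C)$ be smooth, equivariant and $L$-Lipschitz for $\|\cdot\|_2$, with $\sup_N\|F_N(Y^N)\|_{L^2}<\infty$. For each $k\ge1$, every subsequence has a further subsequence and a non-commutative polynomial $p$ of degree less than $k$ such that*
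$$\limsup_N\|F_N(Y^N)-p(Y^N)\|_{L^2}\le\frac{7mRL}{\sqrt k}.$$

**Credits for methods.** Passing to the limit in de Bruijn's identity follows [J1]. Lemma 2.2 is a zero-curvature form of the Hodge estimate for curl-free symmetric tensors used by Balasubramanian and Kasiviswanathan [BK] for the KLS conjecture; we give a full proof. Lemma 4.1 is a higher-order matrix version of Voiculescu's free Poincaré inequality. Lemma 3.2 uses the deficit in the transport proof of the Prékopa–Leindler inequality; compare [M, CE]. The use of Brownian drifts to produce microstates goes back to [BCG, D].

### 1.4 Standard facts

**(S1)** If $X$ has finite variance, then $Y_t=X+\sqrt tG$ has a smooth positive density $e^{-U_t}$, and
$$\nabla U_t(Y_t)=t^{-1/2}\mathbb E[G\mid Y_t],\qquad\nabla^2U_t\le 1/t,\qquad m^2/\|Y_t\|_{L^2}^2\le I_N(Y_t)\le m/t.$$
Marginals and convolutions preserve log-concavity, so $U_t$ is convex if $X$ is log-concave. De Bruijn's identity reads $h_N(Y_t)=h_N(X)+\frac12\int_0^tI_N(Y_s)ds$. Also, $h_N(X)$ is given by (1.1) with $I_N(Y_t)$ in place of $\Phi^*(\lambda_t)$; see [J1, §5].

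**(S2)** The HWI inequality [OV] gives $h_N(A')\le h_N(A)+I_N(A)^{1/2}\|A-A'\|_{L^2}$.

**(S3)** The functions $\chi_R$ and $\underline\chi_R$ are upper semicontinuous. On $\Sigma_R$ we have $\chi_R=\chi$, by [V1, Proposition 2.4] and, in the boundary case, scaling and semicontinuity. For $t>0$, $\Phi^*(\lambda_t)\le m/t$ and $\chi^*(\lambda_t)$ is finite [V2]. By (1.1), $\chi^*(\lambda_t)\downarrow\chi^*(\lambda)$ as $t\downarrow0$.

**(S4)** GUE tuples converge to semicircular families, and $\mathbb P(\|G\|\le3)\to1$. If $X^N$ converges to $\lambda$ and $\mathbb P(X^N\in B_R)\to1$, then $X^N+\sqrt tG$ converges to $\lambda_t$ [AGZ].

## 2. Dimension-free smoothing

In this section $\nu=e^{-U}dx$ is a probability measure on $\mathbb R^n$, with $U$ smooth and convex. Norms are those of $L^2(\nu)$, with the Hilbert–Schmidt norm on tensors. Let $\mathcal W^k$ be the space of functions whose weak derivatives of order at most $k$ lie in $L^2(\nu)$.

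**Proposition 2.1.** *For $f\in\mathcal W^1$, $k\ge1$ and $\varepsilon>0$,*
$$\min_{u\in\mathcal W^k}\big(\|f-u\|^2+\varepsilon^{2k}\|\nabla^ku\|^2\big)\le\varepsilon^2\|\nabla f\|^2.$$
*The minimizer is unique, and it is smooth if $f$ is smooth.*

Every log-concave probability measure satisfies a Poincaré inequality; its constant will not matter. Hence a distribution $u$ with $\nabla^ku\in L^2(\nu)$ belongs to $\mathcal W^k$. Cutoff and mollification show that $C_c^\infty$ is dense in $\mathcal W^k$.

Put $H_k=\{\nabla^ku:u\in\mathcal W^k\}$. By the Poincaré lemma, $H_k$ consists of the symmetric $k$-tensor fields in $L^2(\nu)$ whose distributional gradient is symmetric. It is therefore closed. The operator $D_k=\nabla:H_k\to H_{k+1}$, with domain $\nabla^k\mathcal W^{k+1}$, is closed, densely defined and onto.

**Lemma 2.2.** *If $w\in\operatorname{Dom}D_k^*$, then $w\in\operatorname{Dom}D_{k+1}$ and $\|D_{k+1}w\|\le\|D_k^*w\|$.*

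*Proof.* Let $(\delta\eta)_I=\sum_a(-\partial_a+\partial_aU)\eta_{aI}$ be the formal adjoint of $\nabla$. For smooth compactly supported fields, integration by parts gives
$$\langle\delta\eta,\delta\eta'\rangle=\int\sum_{a,b,I}\partial_b\eta_{aI}\,\partial_a\eta'_{bI}\,d\nu+Q(\eta,\eta'),\tag{2.1}$$
where $Q(\eta,\eta')=\int\sum\partial_{ab}U\,\eta_{aI}\eta'_{bI}\,d\nu$ is positive semidefinite.

*Step 1: a pointwise inequality.* Let $k\ge1$, let $S$ be a smooth compactly supported symmetric $k$-tensor field, and put $\eta=KS:=\nabla S-\operatorname{Sym}\nabla S$. We claim that
$$Q(\eta,\eta)\le\|\delta\eta\|^2.\tag{2.2}$$

At a point, write $\nabla\eta=B-C$, where $B=\nabla^2S$ and $C$ is the symmetrization of $B$ in its last $k+1$ indices. Let $\sigma$ swap the first two indices, so that $\sigma B=B$. By (2.1), it suffices to show $\langle\sigma(B-C),B-C\rangle\ge0$.

Subtracting the total symmetrization of $B$ from both $B$ and $C$, we may assume that it vanishes. Pairing the vanishing total symmetrization of $C$ with $C$ gives $|C|^2+(k+1)\langle\sigma C,C\rangle=0$. Hence
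$$|C|^2=\langle B,C\rangle=\Big\langle B,\frac{C+\sigma C}2\Big\rangle\le|B||C|\sqrt{\frac k{2k+2}}.$$
So $|B|^2\ge(2+2/k)|C|^2$, and
$$\langle\sigma(B-C),B-C\rangle=|B|^2-\Big(2+\frac1{k+1}\Big)|C|^2\ge0.$$

*Step 2: the fields $\delta KS$ are dense in $H_k^\perp$.* Here the complement is taken among symmetric $k$-tensor fields. The fields $\delta KS$ lie in $H_k^\perp$, since $KS$ is pointwise orthogonal to symmetric tensors.

Consider $\begin{pmatrix}0&\delta\\K&0\end{pmatrix}$, whose second component consists of tensors $\eta_{aI}$ symmetric in $I$ with $\operatorname{Sym}\eta=0$. After conjugation by $e^{-U/2}$, it is a formally symmetric first-order operator on $L^2(dx)$ with smooth coefficients and constant principal symbol. By Chernoff's theorem [C], all powers of such an operator are essentially self-adjoint on $C_c^\infty$. Thus $\delta K$ is essentially self-adjoint, and its closure is $\overline K^*\overline K$. A field orthogonal to its range lies in $\ker\overline K\subset H_k$, which proves density.

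*Step 3: the inequality on $\mathcal C=\nabla^{k+1}C_c^\infty$.* For $w\in\mathcal C$, the field $D_k^*w$ is the projection of $\delta w$ onto $H_k$. Let $r=\delta w-D_k^*w$, which is zero if $k=0$.

For $k\ge1$ and $\eta=KS$, the first term of (2.1) for the pair $(w,\eta)$ vanishes, because $\nabla w$ is totally symmetric. By (2.2),
$$|\langle r,\delta\eta\rangle|=|\langle\delta w,\delta\eta\rangle|=|Q(w,\eta)|\le Q(w,w)^{1/2}\|\delta\eta\|.$$
Step 2 gives $\|r\|^2\le Q(w,w)$. Using (2.1) again,
$$\|D_k^*w\|^2=\|\nabla w\|^2+Q(w,w)-\|r\|^2\ge\|\nabla w\|^2.$$

*Step 4: $\mathcal C$ is a core for $D_k^*$.* We must show $(D_k^*|_{\mathcal C})^*=D_k$. Since $D_k$ is onto, it suffices to show that each $\nabla^ku$ in the kernel of this adjoint satisfies $\nabla^{k+1}u=0$.

Such a $u\in\mathcal W^k$ solves the elliptic equation $\delta^{k+1}\nabla^{k+1}u=0$, so it is smooth. Test the equation against $\psi^{2k+2}u$, where $\psi$ is a standard cutoff at scale $\rho\ge1$. The derivatives of $\psi^{2k+2}$ of orders $1,\dots,k+1$ are $O(\psi^{k+1}/\rho)$. Therefore
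$$\|\psi^{k+1}\nabla^{k+1}u\|\le C\rho^{-1}\|u\|_{\mathcal W^k}\to0\qquad(\rho\to\infty).$$
The lemma follows from Steps 3 and 4, since $D_{k+1}$ is closed. ∎

*Proof of Proposition 2.1.* The operator $\nabla^k$ is closed on $\mathcal W^k$, so there is a unique minimizer $u$. With $g=f-u$,
$$\langle g,v\rangle=\varepsilon^{2k}\langle\nabla^ku,\nabla^kv\rangle\qquad(v\in\mathcal W^k).$$
Smoothness follows by elliptic regularity.

This equation shows that $g$ is orthogonal to all polynomials of degree less than $k$. By the iterated Poincaré inequality, for $0\le j\le k$ there is $w_j\in H_j$ with $\langle g,v\rangle=\langle w_j,\nabla^jv\rangle$ for all $v\in\mathcal W^j$. We have
$$w_0=g,\qquad w_k=\varepsilon^{2k}\nabla^ku,\qquad D_j^*w_{j+1}=w_j.$$
For $1\le j<k$, Lemma 2.2 gives
$$\|w_j\|^2=\langle D_jw_j,w_{j+1}\rangle\le\|w_{j-1}\|\|w_{j+1}\|.$$
Hence $\|w_1\|\le\|w_0\|^{1-1/k}\|w_k\|^{1/k}$.

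Let $M$ be the minimum. Then $\|w_0\|\le\sqrt M$ and $\|w_k\|\le\varepsilon^k\sqrt M$, so
$$M=\langle g,f\rangle=\langle w_1,\nabla f\rangle\le\varepsilon\sqrt M\,\|\nabla f\|.\qquad∎$$

## 3. Norm bounds and concentration

**Lemma 3.1.** *There is an absolute constant $r_0$ with the following property. If one Hermitian matrix $X$ of size $N\ge2$ has an invariant log-concave density, then for every $a>0$,*
$$\mathbb P(\tau|X|\le a,\ \|X\|\ge r_0a)\le e^{-N}.$$

*Proof.* Scale so that $a=1$, and take $r_0\ge68$. The unordered eigenvalues have density $f(s)\Delta(s)^2$, where $f$ is symmetric and log-concave and $\Delta$ is the Vandermonde determinant. Considering also $-X$, it suffices to bound by $e^{-N}/2N$ the probability of
$$\Omega=\Big\{s:\sum_i|s_i|\le N,\ s_1=\max_i|s_i|\ge r_0\Big\}.$$

Let $\theta(x)=(20-|x-10|)_+$ and $\Theta=\sum_{i\ge2}\theta(s_i)$. For $0\le\delta\le1/9$, define
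$$s_1'=s_1-\delta\Theta,\qquad s_i'=s_i+\delta\theta(s_i)\quad(i\ge2).$$
The map $s\mapsto s'$ is bi-Lipschitz, with Jacobian $J=\prod_{i\ge2}(1+\delta\theta'(s_i))$.

Fix $s\in\Omega$. Since $\theta(s_1)=0$ and $|\theta(x)-10|\le|x|$, we have $9N\le\Theta\le11N$. The values of $\delta$ for which $s_1'\in[30,34]$ thus lie in $[s_1/(22N),1/9]$. For these values we have three estimates.

(i) The coordinates that increase stay at most $30\le s_1'$. So $s'$ arises from $s$ by transfers from a larger coordinate to smaller ones, and is a convex combination of permutations of $s$. Hence $f(s')\ge f(s)$.

(ii) The quantity $J\,\Delta(s_2',\dots,s_N')^2/\Delta(s_2,\dots,s_N)^2$ is the product of the divided differences of $x+\delta\theta(x)$ over all ordered pairs $i,j\ge2$. At least $0.9N$ of these coordinates lie in $(-10,10)$, where $\theta'=1$. The product is therefore at least
$$(1+\delta)^{0.81N^2}(1-\delta)^{0.19N^2}\ge e^{\delta N^2/2}\ge e^{Ns_1/44}.$$

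(iii) As $\delta$ varies, $\prod_{i\ge2}(s_1'-s_i')$ is a polynomial in $s_1'$ of degree $N-1$ with leading coefficient at least $1$. By the extremality of Legendre polynomials, its square has integral at least $2/N$ over $[30,34]$. On the other hand, $\prod_{i\ge2}(s_1-s_i)^2\le(2s_1)^{2N}$.

Integrate the inequality $\int_\Omega f(s')\Delta(s')^2J\,ds\le1$ over $\delta\in[0,1/9]$, and use $|d\delta|=ds_1'/\Theta$. This gives
$$\frac19\ge\mathbb P(\Omega)\,\frac2{11N^2}\inf_{r\ge r_0}e^{Nr/44}(2r)^{-2N}.$$
A large absolute $r_0$ gives the required bound. ∎

**Proof of Theorem A(1).** Apply Lemma 3.1 to each marginal, using $\tau|X_j|\le\tau(X_j^2)^{1/2}$. ∎

By Borell's lemma on norms of log-concave vectors, all moments of $\|X^N\|$ are then bounded uniformly in $N$. We use the resulting uniform integrability without further comment.

**Lemma 3.2.** *Let $\mu$ have an invariant log-concave density on $E_N$. Let $A,B\subset B_R$ be invariant Borel sets with $\|x^\circ-y^\circ\|_2\ge\delta$ for all $x\in A$ and $y\in B$. Then, for an absolute constant $c>0$,*
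$$\mu(A)\mu(B)\le\exp\big(-cN^2\delta^2/(mR^2)\big).$$

*Proof.* Assume both measures are positive, and let $f$ be the density. Let $T=\nabla\varphi$ be the Brenier map from $\mu_A=\mu(\cdot\mid A)$ to $\mu(\cdot\mid B)$. Since $B$ is bounded, we may take $\varphi$ convex and globally Lipschitz. By uniqueness of $T$, we may average $\varphi$ to make it invariant.

By [M], the Alexandrov Hessian $M=\nabla^2\varphi$ satisfies $f(x)/\mu(A)=f(Tx)\det M/\mu(B)$ for $\mu_A$-almost every $x$. Changing variables by the injective monotone map $(x+Tx)/2$ and using log-concavity, we get
$$1\ge\int_A f\Big(\frac{x+Tx}2\Big)\det\frac{1+M}2\,dx\ge\sqrt{\mu(A)\mu(B)}\int\det\frac{1+M}{2\sqrt M}\,d\mu_A.$$
Put $D(x)=\operatorname{Tr}\min((M-1)^2,1)$. We have $\log\frac{1+s}{2\sqrt s}\ge c'\min((s-1)^2,1)$ for $s>0$. Jensen's inequality therefore yields
$$\mu(A)\mu(B)\le\exp\Big(-2c'\int D\,d\mu_A\Big).$$

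For $z\in E_N$, define $K_z:M_N(\mathbb C)_{sa}\to E_N$ by $K_za=(i[a,z_j])_j$. Its operator norm is at most $2\sqrt m\|z\|$, and $\|K_z\|_{HS}^2=2N^2\|z^\circ\|_2^2$. Differentiating the equivariance of $T$ gives $(M-1)K_x=K_{Tx-x}$.

Let $P$ be the spectral projection on which $|M-1|>1$. Then
$$2N^2\delta^2\le\|(1-P)(M-1)K_x\|_{HS}^2+\|PK_{Tx-x}\|_{HS}^2\le16mR^2D(x).\qquad∎$$

**Corollary 3.3.** *Let $X^N$ be admissible and convergent, with $\mathbb P(X^N\in B_R)\to1$. Let $\psi_N$ be invariant real functions that are uniformly bounded and uniformly $\|\cdot\|_2$-Lipschitz on $B_R$. Then every subsequence has a further subsequence along which $\psi_N(X^N)$ converges in probability to a constant.*

*Proof.* Let $a=\lim\tau(X^N)$. Choose $\delta_N\to0$ so that $K_N=B_R\cap\{|\tau(x)-a|\le\delta_N\}$ has probability tending to one. Let $b_N$ be a median of $\psi_N(X^N)$. For $\eta>0$, apply Lemma 3.2 to $K_N\cap\{\psi_N\le b_N\}$ and $K_N\cap\{\psi_N\ge b_N+\eta\}$, and likewise for $-\psi_N$. This shows that $\psi_N(X^N)-b_N\to0$ in probability, and the $b_N$ are bounded. ∎

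## 4. Proof of Theorem D

For smooth $F:E_N\to M_N(\mathbb C)$, let $\|\nabla^rF(x)\|^2$ be the sum of $\|\partial_{i_1}\cdots\partial_{i_r}F(x)\|_2^2$ over orthonormal coordinates for $|\cdot|$. If $F$ is $L$-Lipschitz for $\|\cdot\|_2$, then $\|\nabla F\|\le\sqrt mL$.

Let $d_k(F,x)$ be the $\|\cdot\|_2$-distance from $F(x)$ to the span of the words in $x$ of length less than $k$.

**Lemma 4.1.** *If $F$ is smooth and equivariant, $x\in B_R$, and $\kappa=2R\sqrt m$, then*
$$d_k(F,x)\le\kappa^k\Big(\frac1{k!}+\frac1N\Big)^{1/2}\|\nabla^kF(x)\|+\frac2N\sum_{r<k}r\kappa^r\|\nabla^rF(x)\|.$$

*Proof.* Extend derivatives complex-multilinearly. Write $be_j$ for the tuple with $b$ in position $j$ and zeros elsewhere. For $J=(j_1,\dots,j_r)$, define a functional on $M_N^{\otimes(r+1)}$, whose slots are numbered $0,\dots,r$, by
$$\Theta_J(b_0\otimes\cdots\otimes b_r)=\operatorname{Tr}\big(b_0\,\nabla^rF(x)[b_1e_{j_1},\dots,b_re_{j_r}]\big).$$
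With normalized $2$-norms on tensor powers, Cauchy–Schwarz gives
$$\Big|N^{-r-1}\sum_{|J|=r}\Theta_J(W_J)\Big|\le\|\nabla^rF(x)\|\Big(\sum_J\|W_J\|_2^2\Big)^{1/2}.\tag{4.1}$$

Write $a^{(s)}$ for $a$ acting in slot $s$. Equivariance says that $\nabla F(y)[[a,y]]=[a,F(y)]$. Differentiating $r$ times in $y$ gives
$$\sum_j\Theta_{Jj}(W\otimes[a,x_j])=\sum_{s=0}^r\Theta_J([W,a^{(s)}]).$$
Let $E_{\alpha\beta}$ be the matrix units, and let $S_{st}=\sum_{\alpha,\beta}E_{\alpha\beta}^{(s)}E_{\beta\alpha}^{(t)}$ be the flip of slots $s$ and $t$. Replace $(W,a)$ by $(WE_{\alpha\beta}^{(r)},E_{\beta\alpha})$ and sum over $\alpha,\beta$:
$$\sum_j\Theta_{Jj}\big([(W\otimes1)S_{r,r+1},x_j^{(r+1)}]\big)=\Theta_J\Big(\sum_{s,\alpha,\beta}[WE_{\alpha\beta}^{(r)},E_{\beta\alpha}^{(s)}]\Big).\tag{4.2}$$

Suppose $W=PA$, where $P$ permutes the slots, $A=A_0\otimes\cdots\otimes A_r$, and $\tau(A_r)=0$. Since $P$ commutes with $\sum_sE_{\beta\alpha}^{(s)}$, the argument on the right of (4.2) equals
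$$NW+P\sum_{s<r}\Big(AS_{sr}-A_r^{(r)}S_{sr}(A_0\otimes\cdots\otimes A_{r-1}\otimes1)\Big).\tag{4.3}$$
The sum in (4.3) has $2$-norm at most $2r\|A_r\|_2\prod_{s<r}\|A_s\|$.

Let $g^*$ be the component of $F(x)$ orthogonal to the words of length less than $k$. Then $\|g\|_2=d_k(F,x)$, and $\tau(gw)=0$ for each such word $w$. Put
$$C_r=S_{01}S_{12}\cdots S_{r-1,r},\qquad A_J=g^{(r)}\big(x_{j_1}^{(r)}-x_{j_1}^{(0)}\big)\cdots\big(x_{j_r}^{(r)}-x_{j_r}^{(r-1)}\big),$$
and
$$c_r=N^{-r-1}\sum_{|J|=r}\Theta_J(C_rA_J).$$
Then $c_0=\|g\|_2^2$. Moving the flip to the left shows that
$$[(C_rA_J\otimes1)S_{r,r+1},x_j^{(r+1)}]=C_{r+1}A_{Jj}.$$
The operator $A_J$ is a signed sum of $2^r$ elementary tensors, each containing one $g$ and $r$ letters $x_j$. For $r<k$, the last factor of each has trace zero. Thus (4.1)–(4.3) give
$$|c_{r+1}-c_r|\le\frac{2r}N\kappa^r\|g\|_2\|\nabla^rF(x)\|\qquad(r<k).\tag{4.4}$$

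Since $\nabla^kF$ is symmetric, in $c_k$ we may replace $C_kA_J$ by
$$\overline W_J=\frac1{k!}\sum_\pi P_\pi C_kA_{\pi^{-1}J}P_\pi^{-1},$$
where $\pi$ runs over the permutations of slots $1,\dots,k$. Each summand has $2$-norm at most $(2R)^k\|g\|_2$.

The $k!$ cycles $P_\pi C_kP_\pi^{-1}$ are distinct. So the inner product of two different summands is a signed sum of $4^k$ normalized traces of operators $P(B_0\otimes\cdots\otimes B_k)$ with $P\ne1$. Such a $P$ has at most $k$ cycles on the $k+1$ slots. By Hölder's inequality, each trace is at most $N^{-1}R^{2k}\|g\|_2^2$ in modulus. Hence
$$\sum_J\|\overline W_J\|_2^2\le\kappa^{2k}\Big(\frac1{k!}+\frac1N\Big)\|g\|_2^2.$$
Bound $c_k$ by (4.1), add the errors (4.4), and divide by $\|g\|_2$. ∎

**Proof of Theorem D.** Set $\varepsilon=\kappa(k!)^{-1/(2k)}\le\kappa\sqrt{e/k}$. Apply Proposition 2.1, with $\nu$ the law of $Y=Y^N$, to each real coordinate of $F_N$. The resulting smooth minimizer $\widetilde F_N$ is equivariant by uniqueness, and
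$$\|F_N-\widetilde F_N\|_{L^2(\nu)}\le\varepsilon\sqrt mL,\qquad\|\nabla^k\widetilde F_N\|_{L^2(\nu)}\le\varepsilon^{1-k}\sqrt mL.$$
Conditioning on $X^N$ and expanding in Hermite polynomials gives, for $r\le k$,
$$t^r\|\nabla^r\widetilde F_N\|_{L^2(\nu)}^2\le k!\,\|\widetilde F_N\|_{L^2(\nu)}^2+t^k\|\nabla^k\widetilde F_N\|_{L^2(\nu)}^2.$$
So the intermediate derivatives are bounded uniformly in $N$. Lemma 4.1 applied to $\widetilde F_N$ now gives
$$\limsup_N\|1_{B_R}(Y)\,d_k(F_N,Y)\|_{L^2}\le2\varepsilon\sqrt mL\le7mRL/\sqrt k.\tag{4.5}$$

It remains to make the coefficients deterministic. Consider the Gram matrix of $F_N(y)$ and the words in $y$ of length less than $k$. Its entries are invariant, uniformly bounded and uniformly Lipschitz on $B_R$. By Corollary 3.3, along a subsequence their values at $Y$ converge in probability to constants.

The limiting block for the words is their Gram matrix under $\lambda_t$, where $\lambda$ is the limit of $X^N$. This block is nonsingular. Indeed, realize $\lambda_t$ by $x+\sqrt ts$ with $s$ a free semicircular family. If $p$ has degree $d$, the inner product of $p(x+\sqrt ts)$ with the Wick product in $s$ of a word $w$ of length $d$ is $t^{d/2}$ times the coefficient of $w$ in $p$.

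The coefficients of the best approximation therefore converge in probability to those of a fixed polynomial $p$. Thus $\|F_N(Y)-p(Y)\|_2-d_k(F_N,Y)\to0$ in probability. Uniform integrability and (4.5) finish the proof. ∎

If $F_N$ takes self-adjoint values, we may replace $p$ by $(p+p^*)/2$.

## 5. Fisher information and entropy

In §§5 and 6, $X=X^N$ is admissible and converges to $\lambda$, and $Y_t=X+\sqrt tG$.

### 5.1 Positive times

Fix $t>0$. By (S1), the score $\xi^N=\nabla U_t$ is smooth, equivariant and $1/t$-Lipschitz, and $\|\xi^N(Y_t)\|_{L^2}^2=I_N(Y_t)\le m/t$.

Let $y$ have law $\lambda_t$, with conjugate variables $\xi_j$, and let $\partial_j$ be the free difference quotient. For each polynomial $q$, Gaussian integration by parts gives
$$\mathbb E\tau\big(\xi^N_j(Y_t)q(Y_t)\big)=\mathbb E(\tau\otimes\tau)\big(\partial_jq(Y_t)\big)\longrightarrow\tau(\xi_jq(y)).$$
Expanding squares, we obtain
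$$\|\xi_j^N(Y_t)-q(Y_t)\|_{L^2}^2=\|\xi_j^N(Y_t)\|_{L^2}^2-\|\xi_j\|_2^2+\|\xi_j-q(y)\|_2^2+o(1).$$
Taking $q(y)$ close to $\xi_j$ shows that $\liminf\|\xi_j^N(Y_t)\|_{L^2}\ge\|\xi_j\|_2$. For the opposite bound, take $q$ from Theorem D along a subsequence realizing the $\limsup$, and let $k\to\infty$.

This proves the first limit below. The second follows from (S1) and dominated convergence:
$$I_N(Y_t)\to\Phi^*(\lambda_t),\qquad h_N(Y_t)\to\chi^*(\lambda_t)\qquad(t>0).\tag{5.1}$$

### 5.2 Time zero

**Lemma 5.1.** *Let $(A,B)\in\mathbb R^m\times\mathbb R^{n-m}$, with $n>m$, have a log-concave density, and suppose $A$ and $B$ are uncorrelated. Then*
$$\big|h(A,B)-h(B)-\tfrac12\log\det\operatorname{Cov}A\big|\le C_m\log n.$$

*Proof.* After separate affine changes of $A$ and $B$, the density $f$ is isotropic. Subadditivity gives $h(A,B)\le h(B)+\frac m2\log2\pi e$.

An isotropic log-concave density satisfies $f(z)\ge e^{-Cn}\sup f$ for $|z|\le1/9$ [LV, Theorem 5.14]. For such $z$, log-concavity gives $f((1-\frac1n)x+\frac zn)\ge e^{-C}f(x)$. Integrate over those $z$ lying in $\mathbb R^m\times\{0\}$. With $f_B$ the density of $B$, the probability density
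$$q(b)=(1-\tfrac1n)^{n-m}f_B\big((1-\tfrac1n)b\big)$$
then satisfies $q(b)\ge c_mn^{-m}f(a,b)$. Hence $h(B)\le-\mathbb E\log q(B)\le h(A,B)+C_m\log n$. ∎

Entropy and Fisher information of traceless tuples are computed in the traceless subspace.

**Lemma 5.2.** *If the covariance of $\lambda$ is nonsingular, there is $C$ such that $I_N(Y_t^\circ)\le Ct^{-2/3}$ for all large $N$ and all $0<t\le1$.*

*Proof.* Let $Y=Y_t^\circ$ have density $e^{-U}$, and put $\xi=\nabla U(Y)=t^{-1/2}\mathbb E[G^\circ\mid Y]$. Let $M$ be a uniform bound for $\|Y\|_{L^2}$.

Let $\beta\le1/t$ be the largest eigenvalue of the matrix $(\mathbb E\tau(\xi_i\xi_j))_{ij}$. Rotate the $m$ variables so that $e_1$ is a corresponding eigenvector. With $Z=G_1^\circ$, we have
$$\mathbb E\tau(\xi_jZ)=\sqrt t\,\beta\,\delta_{j1},\qquad I_N(Y)=\|\xi\|_{L^2}^2\le m\beta.\tag{5.2}$$

Let $Z'=\rho Z+\sqrt{1-\rho^2}Z''$, where $0\le\rho\le1$ and $Z''$ is an independent traceless GUE matrix. Couple a copy $W$ of $Y$ invariantly to $Z'$ so that $W_1$ and $Z'$ have independent spectra and the same ordered eigenvectors. Take $W$ conditionally independent of everything else given $Z'$, and put $b=\mathbb E\tau(W_1Z')\in[0,M]$.

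The number $b$ is bounded away from zero, uniformly in $t\le1$ and large $N$. Otherwise, choose a sequence $N\to\infty$ along which $b\to0$ and both $t$ and the rotation converge. Along it, $\tau(W_1Z')$ tends to the integral of the product of two quantile functions. One is that of the semicircle law. The other is nonconstant, since the covariance is nonsingular. By Chebyshev's integral inequality this integral is positive, a contradiction.

Convexity gives $\mathbb E\langle\nabla U(Y),W-Y\rangle\le\mathbb EU(W)-\mathbb EU(Y)=0$. Integration by parts gives $\mathbb E\langle\nabla U(Y),Y\rangle=m(N^2-1)$. Therefore
$$\sum_j\mathbb E\tau(\xi_jW_j)\le m.$$

Expand $\mathbb E[W\mid Z']$ in Hermite polynomials. Its mean is zero. By Schur's lemma, each component of its linear part is a multiple of $Z'$, and the first multiple is $b/(1-N^{-2})$. Averaging over $Z''$ multiplies the part of degree $d$ by $\rho^d$. With (5.2), this gives
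$$m\ge\rho b\sqrt t\,\beta-\rho^2M\sqrt{m\beta}.$$
Choose $\rho=b\sqrt{t\beta}/(2M\sqrt m)\le\frac12$. Then $b^2t\beta^{3/2}\le4Mm^{3/2}$, which proves the lemma. ∎

By invariance, $\tau(X)$ and $X^\circ$ are uncorrelated. Lemma 5.1 shows that the left side of (1.2) equals $h_N(X^\circ)+o(1)$. Since $t/N^2\le\operatorname{Cov}\tau(Y_t)\le C$, the same lemma and (5.1) give $h_N(Y_t^\circ)\to\chi^*(\lambda_t)$.

If the covariance of $\lambda$ is nonsingular, de Bruijn's identity and Lemma 5.2 yield, for $0<t\le1$,
$$\chi^*(\lambda_t)-Ct^{1/3}\le\liminf h_N(X^\circ)\le\limsup h_N(X^\circ)\le\chi^*(\lambda_t).$$
Taking $t=1$ shows that these limits are finite. Letting $t\downarrow0$ gives $h_N(X^\circ)\to\chi^*(\lambda)$.

If the covariance is singular, the last inequality still holds. By (5.1) and the Gaussian entropy bound,
$$\chi^*(\lambda_t)\le\tfrac12\log\det\big(2\pi e(\operatorname{Cov}\lambda+t)\big)\to-\infty.$$
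So $h_N(X^\circ)\to-\infty=\chi^*(\lambda)$.

This proves Theorem A(3) and the finiteness criterion, with $\chi^*$ in place of $\chi$.

## 6. Microstates in every dimension

We approximate the ensemble by a fixed polynomial in GUE matrices, which can then be evaluated in any dimension.

**Proposition 6.1.** *Let $0<t\le1$ and $\eta>0$. There is an $m$-tuple $P$ of self-adjoint polynomials in a finite family $\mathbf G$ of independent GUE matrices such that:*

1. *along a subsequence of $\mathcal N$, for suitable couplings, $\limsup\|P(\mathbf G^N)-Y_t\|_{L^2}\le\eta$;*
2. *along all integers $n$, $\liminf h_n(P(\mathbf G^n))\ge\chi^*(\lambda_t)-\eta$.*

*Proof.* After a scalar translation, $\lambda$ has mean zero. Write $Y=Y_t$, and choose $R$ with $\mathbb P(Y\in B_R)\to1$. Constants may depend on $t$ and on the sequence.

We use the Föllmer process [F, L]. Let $Z_s$, $0\le s\le1$, be $sY$ plus an independent Brownian bridge. Then
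$$Z_s=W_s+\int_0^su_r\,dr,\qquad u_s=b_s(Z_s)=\frac{\mathbb E[Y\mid Z_s]-Z_s}{1-s}.$$
Here $W$ is a standard Brownian motion and $u$ is a martingale ending at $u_1=Y-\nabla U_t(Y)$. In particular $\|u_1\|_{L^2}\le C$. Föllmer's entropy formula reads
$$h_N(Y)=\frac m2\log2\pi+\frac12\|Y\|_{L^2}^2-\frac12\int_0^1\|u_s\|_{L^2}^2ds.\tag{6.1}$$

If $e^{-U^{(s)}}$ is the density of $Z_s$, then $b_s(z)=z/s-\nabla U^{(s)}(z)$. The variable $Z_s$ is $sX$ plus an independent Gaussian of variance at least $st$. So (S1) gives
$$\frac1s-\frac1{st}\le\nabla b_s\le\frac1s.\tag{6.2}$$

*Step 1: the initial drift is small.* Fix $0<s\le1/2$. Put
$$\phi(Z_s)=\mathbb E[Y\mid Z_s],\qquad F(y)=\mathbb E\phi\big(sy+\sqrt{s(1-s)}G\big),\qquad\alpha=\|\phi(Z_s)\|_{L^2}.$$
Then $\alpha^2=\sum_j\mathbb E\tau(Y_jF_j(Y))$. Bessel's inequality for the first Hermite coefficients gives $\|\nabla F(Y)\|_{L^2}\le\sqrt{2s}\,\alpha$.

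Lemma 4.1 with $k=1$ gives $\|F(y)^\circ\|_2\le C\|\nabla F(y)\|$ on $B_R$. The scalar parts contribute $o(1)$ to $\alpha^2$, because $\tau(Y)\to0$ in $L^2$. The complement of $B_R$ also contributes $o(1)$. Thus $\alpha^2\le C\sqrt s\,\alpha+o(1)$. Since $\|Z_s\|_{L^2}\le C\sqrt s$, we conclude that
$$\limsup_N\|u_s\|_{L^2}\le C\sqrt s.\tag{6.3}$$

*Step 2: discretization.* Take an integer $\ell\ge\max(2,1/t)$. Set $\Delta=\ell^{-2}$, $s_k=k\Delta$ and $G^k=\Delta^{-1/2}(W_{s_k}-W_{s_{k-1}})$. Define $\widehat Z_0=0$ and, for $0\le k<\ell^2$,
$$\widehat Z_{k+1}=\widehat Z_k+\Delta\widehat u_k+\sqrt\Delta\,G^{k+1},\qquad\widehat u_k=\begin{cases}0,&k<\ell,\\b_{s_k}(\widehat Z_k),&k\ge\ell.\end{cases}$$
By (6.2), the map $z\mapsto z+\Delta b_{s_k}(z)$ is $(1+1/k)$-Lipschitz for $k\ge\ell$.

Put $e_k=\|\widehat Z_k-Z_{s_k}\|_{L^2}/s_k$ and $d_k=\|u_{s_{k+1}}-u_{s_k}\|_{L^2}$. The Lipschitz bound and the martingale property give
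$$e_\ell\le\|u_{1/\ell}\|_{L^2},\qquad e_{k+1}\le e_k+\frac{d_k}{k+1}\quad(k\ge\ell),\qquad\sum_kd_k^2\le C.$$
By (6.3) and Cauchy–Schwarz, $e_k\le C\ell^{-1/2}+o(1)$ for all $k\ge\ell$. By (6.2), $\|\widehat u_k-u_{s_k}\|_{L^2}\le e_k/t$ for these $k$. The step process with values $\widehat u_k$ is therefore within $C\ell^{-1/2}+o(1)$ of $u$ in $L^2(ds\otimes\mathbb P)$, with $C$ independent of $\ell$.

*Step 3: polynomial drifts.* For fixed $\ell$, each $\widehat u_k$ is a smooth equivariant function of $(G^1,\dots,G^k)$. Its Lipschitz constant and $L^2$ norm are bounded uniformly in $N$. Theorem D applies to GUE tuples, since such a tuple is the sum of two independent ones of variance $1/2$.

Along a subsequence, we thus obtain self-adjoint polynomial tuples $p_k(G^1,\dots,G^k)$ within $1/\ell$ of $\widehat u_k$ in $L^2$, with $p_k=0$ for $k<\ell$. Set
$$P=\sum_{k=0}^{\ell^2-1}\big(\sqrt\Delta\,G^{k+1}+\Delta p_k\big).$$
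Then $\limsup\|P-Y\|_{L^2}\le C\ell^{-1/2}$.

Now work in any dimension $n$. By the chain rule, the joint law of the summands has relative entropy $\frac12\Delta\sum_k\mathbb E|p_k|^2$ with respect to the law of the Gaussian increments. Taking the sum cannot increase relative entropy, so
$$h_n(P(\mathbf G^n))\ge\frac m2\log2\pi+\frac12\|P(\mathbf G^n)\|_{L^2}^2-\frac\Delta2\sum_k\|p_k(\mathbf G^n)\|_{L^2}^2.$$
The right side involves only finitely many GUE moments, so it converges as $n\to\infty$ through all integers. We compute its limit along our subsequence. By (6.1), (5.1) and Step 2, the limit is at least $\chi^*(\lambda_t)-C\ell^{-1/2}$. Take $\ell$ large. ∎

**Completion of the proof of Theorem A.** We show that
$$\underline\chi_R(\lambda)\ge\chi^*(\lambda)\quad\text{whenever }\lambda\in\Sigma_R.\tag{6.4}$$
Together with $\underline\chi\le\chi\le\chi^*$ [BCG] and §5, this proves the theorem.

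Suppose first that $\lambda\in\Sigma_{R_0}$ with $R_0<R$. Take $t\le1$ with $R_0+5\sqrt t\le R$. Let $\Psi$ truncate the spectrum of each matrix at $\pm(R_0+2\sqrt t)$. This map is $1$-Lipschitz for $\|\cdot\|_2$, and $\|\Psi(Y_t)-Y_t\|_{L^2}\to0$.

Take $P=P(\mathbf G^n)$ from Proposition 6.1. As $n\to\infty$ through all integers, $\Psi(P)$ converges to a law $\lambda^\eta$, and $\|\Psi(P)-P\|_{L^2}$ converges. Comparison with $Y_t$ along the subsequence shows that the latter limit is at most $2\eta$. It also shows that $\lambda^\eta\to\lambda_t$ as $\eta\to0$, since moments are $\|\cdot\|_2$-Lipschitz on norm balls.

Put $A^n=\Psi(P)+\sqrt tG$. By (S1), (S2) and $h_n(P+\sqrt tG)\ge h_n(P)$,
$$\liminf_nh_n(A^n)\ge\chi^*(\lambda_t)-\eta-2\eta\sqrt{m/t}.\tag{6.5}$$

For a neighborhood $O$ of $(\lambda^\eta)_t$, (S4) gives $\epsilon_n:=\mathbb P(A^n\notin\Gamma_R(O))\to0$. Split the entropy according to this event, and use the Gaussian bound on the exceptional part:
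$$h_n(A^n)\le\frac{\log2}{n^2}+(1-\epsilon_n)\,v_n(\Gamma_R(O))+\frac{m\epsilon_n}2\log\frac C{\epsilon_n}.$$
So $\underline\chi_R((\lambda^\eta)_t)$ is at least the right side of (6.5).

Letting $\eta\to0$ and using upper semicontinuity gives $\underline\chi_R(\lambda_{2t})\ge\chi^*(\lambda_t)\ge\chi^*(\lambda)$. Letting $t\to0$ gives (6.4).

For general $\lambda\in\Sigma_R$ and $0<r<1$, the dilation of $\lambda$ by $r$ has $\underline\chi_R$ equal to $\underline\chi_{R/r}(\lambda)+m\log r$. By the case just proved, this is at least $\chi^*(\lambda)+m\log r$. Let $r\uparrow1$ and use upper semicontinuity again. ∎

## 7. Convex potentials

**Proof of Theorem B.** Averaging $V_N$ over the unitary group preserves convexity and changes $V_N$ by $o(1)$ uniformly. This affects none of the assertions, so assume that $V_N$ is invariant.

By (S3), $\mathfrak p=\max_{\Sigma_R}(\chi-V)$ is attained, and it is finite. For closed $F\subset\Sigma_R$, a finite covering by microstate neighborhoods gives
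$$\limsup_NN^{-2}\log\int_{\{x\in B_R:\,\lambda_x\in F\}}e^{-N^2V_N}\le\max_F(\chi-V).\tag{7.1}$$

Let $\lambda\in\mathcal G$ have mean $a$. Along a subsequence, choose neighborhoods $O_N$ shrinking to $\lambda$ such that $\Gamma_N=\Gamma_R(O_N)$ satisfies $v_N(\Gamma_N)\to\chi(\lambda)$. By (7.1),
$$\mu_N(\Gamma_N)\ge e^{-o(N^2)}.\tag{7.2}$$
Choose $\delta_N\to0$ so that $\Gamma_N$ lies in the invariant convex set $K_N=B_R\cap\{|\tau(x)-a|\le\delta_N\}$.

Fix a neighborhood $O$ of $\lambda$. Since moments are Lipschitz on $B_R$, the sets $\Gamma_N$ and $K_N\setminus\Gamma_R(O)$ are eventually separated by a fixed $\|\cdot\|_2$-distance. So are their traceless parts, because $\delta_N\to0$. Lemma 3.2 and (7.2) give $\mu_N(K_N\setminus\Gamma_R(O))\le e^{-cN^2}$. Hence $\mu_N(\cdot\mid K_N)$ is an admissible sequence converging to $\lambda$.

Thus $\lambda$ is log-concave, and $\underline\chi_R(\lambda)=\chi(\lambda)$ by (6.4). We may therefore choose the sets $\Gamma_N$ along all integers. This gives $\liminf N^{-2}\log Z_N\ge\mathfrak p$, and (7.1) completes part 1.

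Let $\lambda'\ne\lambda$ be another maximizer, with corresponding sets $\Gamma_N'$. These are eventually at a fixed positive distance from $\Gamma_N$. If the means were equal, the traceless parts would also be separated, and Lemma 3.2 would contradict (7.2). This proves part 2.

Finally, the Brunn–Minkowski inequality gives
$$v_N\big(\tfrac12(\Gamma_N+\Gamma_N')\big)\ge\tfrac12\big(\chi(\lambda)+\chi(\lambda')\big)-o(1).$$
Under (1.3), $V_N\le\frac12(V(\lambda)+V(\lambda'))-\eta+o(1)$ on this set, for some $\eta>0$. Then $N^{-2}\log Z_N\ge\mathfrak p+\eta-o(1)$, contradicting part 1. This proves part 3. ∎

**Proof of Corollary C.** Write $V(x)=\tau(q(x))$. Convexity and integrability give $q(s)\ge c\max_j|s_j|-C$ on $\mathbb R^m$. Average $x$ over the unitaries that are diagonal in an eigenbasis of $x_j$. The result is a diagonal tuple with the same $j$th matrix, so convexity gives
$$V(x)\ge c\max_j\tau|x_j|-C.\tag{7.3}$$
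In particular $Z_N<\infty$.

The inequality $V(x/2)\le\frac12(V(x)+V(0))$ gives
$$\mathbb E\,e^{N^2(V(X^N)-V(0))/2}\le2^{mN^2}.$$
So $V(X^N)$ is bounded by a constant with probability tending to one. By (7.3) and Lemma 3.1, $\mathbb P(X^N\in B_R)\to1$ for all large $R$.

Suppose (1.3) fails. Then there are tuples $x^i,y^i\in B_R$, of varying sizes, with $\|x^i-y^i\|_2\ge\delta$ and midpoint defect tending to zero. The convex polynomials $s\mapsto V(x^i+s(y^i-x^i))$ have bounded degrees and coefficients. A subsequential limit is affine on $[0,1]$, and hence on $\mathbb R$. But $\max_j\tau|x_j^i-y_j^i|\ge\delta^2/(2mR)$, so (7.3) bounds this limit below by $c'|s|-C'$ with $c'>0$. This is impossible for an affine function.

Theorem B now applies for every large $R$. The sequence $X^N$ converges to the unique maximizer on $\Sigma_R$, which is therefore independent of $R$, and $N^{-2}\log Z_N\to\chi(\lambda)-\lambda(q)$. Finally,
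$$h_N(X^N)=\mathbb EV(X^N)+N^{-2}\log Z_N\longrightarrow\chi(\lambda).\qquad∎$$
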